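\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem*{MainTheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\gate}{\mathfrak{g}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\hor}{hor}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\rise}{rise}
\DeclareMathOperator{\cost}{cost}

\title{Biautomaticity and Helly graphs for 3-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which compact 3-manifolds have a biautomatic fundamental group. They are the manifolds whose orientation cover has no Nil or Sol summand, so every automatic 3-manifold group is biautomatic. The main step is to show that the fundamental group of every nongeometric graph manifold acts properly and cocompactly on a Helly graph, whatever its charges and whether or not it has a nonpositively curved metric. We also determine exactly which compact orientable 3-manifolds have a Helly fundamental group.
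\end{abstract}

\section{Introduction}

\subsection{Statement of Main Result}

The theory of automatic groups was developed with 3-manifolds in mind. Epstein, Cannon, Holt, Levy, Paterson and Thurston \cite[Chapter 12]{ech} showed, given geometrization, that the fundamental group of a compact orientable 3-manifold is automatic exactly when no prime summand is a closed Nil or Sol manifold. A group is \emph{biautomatic} if it has a regular language of normal forms which fellow travel under multiplication by a generator on either side. Their theorem does not decide which 3-manifold groups have this stronger property.

\begin{Question}\label{question}
For which compact 3-manifolds $M$ is $\pi_1M$ biautomatic?
\end{Question}

Flat and finite volume hyperbolic manifolds have biautomatic fundamental groups \cite{ech}. Neumann--Reeves \cite{ner} proved that central extensions of hyperbolic groups are biautomatic, which applies to Seifert fibered spaces. For nongeometric manifolds, progress has come from cube complexes, since cocompactly cubulated groups are biautomatic by Niblo--Reeves \cite{nir}. The limits of that approach are known exactly. Hagen--Przytycki \cite{hp} for graph manifolds, and Tidmore \cite{tid} for mixed manifolds, showed that $\pi_1M$ is virtually cocompactly cubulated if and only if $M$ is \emph{chargeless}. This means that each interior Seifert fibered block has Euler number zero with respect to the fibers of its neighbors. Tidmore states biautomaticity in the chargeless mixed case as a corollary.

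When there are charges, the closest result is due to Hagen, Russell, Sisto and Spriano \cite{hrss}. They proved that all nongeometric graph manifold groups are hierarchically hyperbolic. By Haettel--Hoda--Petyt \cite{hhp}, these groups therefore act properly and coboundedly on injective metric spaces, which need not be locally compact. This does not settle Question \ref{question}, because Hughes--Valiunas \cite{hv} found a hierarchically hyperbolic group that is not biautomatic. We know of no earlier proof of biautomaticity for graph manifolds with a charged block.

We answer Question \ref{question} in full. A connected graph is \emph{Helly} if every family of pairwise intersecting balls has a common vertex. A group is \emph{Helly} if it acts properly and cocompactly on a locally finite Helly graph. Chalopin, Chepoi, Genevois, Hirai and Osajda \cite{ccgho} showed that cocompactly cubulated groups are Helly and that Helly groups are biautomatic. Write $M^+$ for $M$ if $M$ is orientable and for its orientation double cover otherwise, in both cases with all boundary spheres filled by balls.

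\begin{MainTheorem}
Let $M$ be a compact connected 3-manifold, possibly nonorientable and with arbitrary boundary. The following are equivalent:
\begin{enumerate}
\item No prime summand of $M^+$ is a closed Nil or Sol manifold.
\item $\pi_1M$ is automatic.
\item $\pi_1M$ is biautomatic.
\item $\pi_1M$ is virtually Helly.
\end{enumerate}
\end{MainTheorem}

The heart of the proof is that the charge is no obstruction to acting on a Helly graph.

\begin{Theorem}\label{graph}
Every group containing the fundamental group of a nongeometric graph manifold with finite index is Helly. So is every admissible group in the sense of Croke--Kleiner \cite{ck}, and every group with an infinite cyclic normal subgroup whose quotient is hyperbolic.
\end{Theorem}

This leads to a classification in which no finite cover is needed.

\begin{Theorem}\label{classification}
Let $M$ be a compact connected 3-manifold.
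\begin{enumerate}
\item If no prime summand of $M^+$ is a closed flat, Nil or Sol manifold, then $\pi_1M$ is Helly.
\item If $M$ is orientable, then $\pi_1M$ is Helly if and only if no prime summand of $M$ is a closed Nil manifold, a closed Sol manifold, or the closed flat manifold with holonomy $\Z/6$.
\end{enumerate}
\end{Theorem}

For closed orientable manifolds, the list in (2) is the same as the list for hierarchically hyperbolic groups in \cite{hrss}. By \cite[Theorem 1.5(5)]{ccgho} we also obtain the following.

\begin{Corollary}
If $M$ is as in Theorem \ref{classification}(1), then $\pi_1M$ acts properly and cocompactly on a proper injective metric space of finite combinatorial dimension, and hence on a space with a convex geodesic bicombing.
\end{Corollary}

This covers closed $\widetilde{SL}(2,\R)$-manifolds and the closed graph manifolds found by Leeb \cite{leeb}, which have no nonpositively curved metric.

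\subsection{Outline of the proof}

Most of the work goes into Theorem \ref{graph}. We use only a few properties of the action of a graph manifold group on its Bass--Serre tree, and we call an action with these properties \emph{admissible}. Each edge group acts on a square grid whose two axes are the fiber directions of the adjacent blocks. A \emph{system of Helly blocks} consists of one Helly graph for each vertex, containing the grids of the incident edges isometrically and with suitable coarse gate maps onto them. Theorem \ref{graph} then reduces to two steps.

\begin{Proposition}\label{step1}
Every admissible action has a system of Helly blocks.
\end{Proposition}

\begin{Proposition}\label{step2}
If an admissible action of $\Gamma$ has a system of Helly blocks, then $\Gamma$ is Helly.
\end{Proposition}

For the first step, we view a block as a $\Z$-bundle over a hyperbolic graph, with a connection for which the neighboring fibers are horizontal. A nonzero charge forces the connection to have curvature. We make the base large enough to dominate this curvature, and we let the cost of a path be its length in the base plus its \emph{signed} vertical displacement. Minimizing cost gives an asymmetric distance $\delta$. The metric $\max\{\delta(x,y),\delta(y,x)\}$ is invariant and integer valued, and it differs by a bounded amount from the $\ell^1$ product of a hyperbolic space and a line. Its Helly hull turns out to be locally finite and cocompact.

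For the second step we glue the blocks along the grids. We show that the resulting graph is coarsely Helly and has stable intervals, which is enough by a criterion from \cite{ccgho}. The fact that the two fiber directions in a grid are different is used twice. It stops errors from accumulating along the tree, and it selects a block in which a given family of balls almost meets.

Several ideas have precedents. The coarse product structure is related to the quasi-isometries of Kapovich--Leeb \cite{kl} and to the quasimorphisms of \cite{hrss}. Taking the maximum of two directed distances is in the spirit of Haettel's metrics on lattices \cite{hae}. Local finiteness of hulls is obtained from a version of Cannon's cone types \cite{can}, following Lang \cite{lang}. The selection of a block is a coarse relative of Miesch's gluing theorem for injective spaces \cite{mie}.

\textbf{Organization.} Section \ref{background} collects background and defines admissible actions and systems of Helly blocks. Section \ref{metric} builds the metric on a block. Sections \ref{blocks} and \ref{gluing} prove Propositions \ref{step1} and \ref{step2}. Section \ref{finale} deduces the theorems above.

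\section{Background}\label{background}

\subsection{3-Manifold Background}\label{3mfld}

The facts in this subsection are standard consequences of geometrization; see \cite{afw}.

\textbf{Free decomposition.} Call a compact connected 3-manifold \emph{reduced} if it is orientable and irreducible, its boundary is empty or incompressible, and its fundamental group is infinite. That group is then torsion-free and one-ended. Cutting $M^+$ along spheres and discs expresses $\pi_1M^+$ as a free product of a free group, finite groups, and the groups of finitely many reduced manifolds $N_i$. The closed $N_i$ are exactly the closed aspherical prime summands of $M^+$.

\textbf{Types.} A reduced manifold $N$ is of one of the following types:
\begin{itemize}
\item[(a)] a closed flat, Nil or Sol manifold;
\item[(b)] an interval bundle over the torus or the Klein bottle;
\item[(c)] a Seifert fibered space whose base orbifold has negative Euler characteristic;
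\item[(d)] a \emph{nongeometric graph manifold}, meaning that all JSJ blocks are Seifert fibered but $N$ is neither Seifert fibered nor Sol;
\item[(e)] a manifold whose torus decomposition has a hyperbolic block.
\end{itemize}
In type (d), the \emph{geometric decomposition} cuts $N$ along tori and one-sided Klein bottles into blocks of type (c). In the universal cover, the fibers on the two sides of each cutting plane are not parallel.

In type (e), each hyperbolic block has a geometrically finite structure whose cusps are its boundary tori. By the combination theorems of Dahmani \cite{dah} and Bigdely--Wise \cite{bw}, $\pi_1N$ is hyperbolic relative to the groups of its \emph{clusters}. These are the maximal connected unions of Seifert fibered blocks, together with product neighborhoods of the JSJ and boundary tori that meet no Seifert fibered block. Every cluster has type (b), (c) or (d).

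\subsection{Helly Graphs}

We regard a connected graph as its vertex set with the path metric. Let $(B,d)$ be a metric space with integer distances and finite balls. An isometric action on $B$ is \emph{geometric} if it has finitely many orbits and finite stabilizers. Put
\[
\langle x,p,y\rangle=d(x,p)+d(p,y)-d(x,y).
\]
We say $p$ is \emph{between} $x$ and $y$ if this number is $0$.

The space $B$ is \emph{coarsely Helly} if there is $\xi$ with the following property. For any finite family of points $x_i$ and integers $r_i\ge0$ with $d(x_i,x_j)\le r_i+r_j$, some point $p$ has $d(p,x_i)\le r_i+\xi$ for all $i$. Since balls are finite, the same then holds for infinite families. A graph has \emph{stable intervals} if there is $\beta$ such that, whenever $y$ and $y'$ are adjacent, each vertex between $x$ and $y'$ is within $\beta$ of a vertex between $x$ and $y$.

\begin{Theorem}\label{known}
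\begin{enumerate}
\item \textup{\cite[Theorem 1.2]{ccgho}} A group acting geometrically on a coarsely Helly graph with stable intervals is Helly.
\item \textup{\cite[Theorems 1.1, 1.3, 1.5]{ccgho}} Hyperbolic groups are Helly. Amalgams and HNN extensions of Helly groups over finite subgroups are Helly. Helly groups are biautomatic.
\item \textup{(Osajda--Valiunas \cite[Theorems 1.1, 1.3]{ov})} A finitely generated relatively hyperbolic group is Helly if and only if its peripheral subgroups are Helly.
\item \textup{(Hoda \cite{hoda})} A finitely generated virtually abelian group of rank $n$ is Helly if and only if its point group is conjugate in $GL_n(\R)$ into the symmetry group of the $n$-cube.
\end{enumerate}
\end{Theorem}

Our metric on a block will not be a path metric, so we need a variant of part (1). Say $B$ has \emph{finite type} if for each $o\in B$ and each integer $R\ge0$, the functions $y\mapsto\min\{\langle x,o,y\rangle,R\}$, for $x\in B$, form a finite set. The graph in the next lemma is the classical discrete injective hull \cite[Section 3]{ccgho}.

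\begin{Lemma}\label{hull}
Let $G$ act geometrically on a metric space $B$ with integer distances and finite balls. Suppose $B$ is coarsely Helly and has finite type. Then $G$ acts geometrically on a locally finite Helly graph $Y$, and there is an equivariant isometric embedding $B\to Y$ with coarsely dense image.
\end{Lemma}

\begin{proof}
Consider the functions $f\colon B\to\Z$ with $f(x)+f(y)\ge d(x,y)$ for all $x,y$. Let $Y$ be the set of pointwise minimal ones, with the supremum metric. Every such function dominates a minimal one. Minimality gives
\begin{equation}\label{extremal}
f(y)=\max_{x\in B}\big(d(x,y)-f(x)\big).
\end{equation}
Thus $f$ is $1$-Lipschitz and $\|f-d(x,\cdot)\|=f(x)$. The map $x\mapsto d(x,\cdot)$ is an equivariant isometric embedding of $B$ in $Y$.

Suppose $f_i\in Y$ and integers $r_i\ge 0$ satisfy $\|f_i-f_j\|\le r_i+r_j$. Then $F=\min_i(f_i+r_i)$ satisfies $F(x)+F(y)\ge d(x,y)$. Choose $f\in Y$ with $f\le F$. From $f\le f_i+r_i$ and \eqref{extremal} we get $f\ge f_i-r_i$, so $\|f-f_i\|\le r_i$ for all $i$. The case of two balls shows that the supremum metric is the path metric of a graph, and the general case shows that this graph is Helly.

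For $f\in Y$, the coarse Helly property gives $p\in B$ with $d(p,\cdot)\le f+\xi$. Then $f(p)\le\xi$ by \eqref{extremal}, so $B$ is $\xi$-dense.

Finally, suppose $f(o)\le R$. The integers $c_x=d(x,o)-f(x)$ lie in $[-R,R]$, and
\[
f(y)-d(o,y)=\max_x\big(c_x-\langle x,o,y\rangle\big).
\]
The left side is at least $-R$, so the maximum does not change if $\langle x,o,y\rangle$ is truncated at $2R$. After truncation, the functions of $y$ being maximized come from a finite set that does not depend on $f$. Hence there are finitely many such $f$, and balls in $Y$ are finite. Since $B$ is coarsely dense, the action on $Y$ is geometric.
\end{proof}

\subsection{Admissible Actions and Systems of Helly Blocks}

Let $\Gamma$ act on a tree $T$ with finitely many orbits of vertices and edges. We allow inversions, and $T$ may be a point. Write $\Gamma_v$ and $\Gamma_e$ for setwise stabilizers.

\begin{Definition}\label{admissible}
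The action is \emph{admissible} if there are infinite cyclic subgroups $Z_v\le\Gamma_v$, with $gZ_vg^{-1}=Z_{gv}$ for all $g\in\Gamma$, such that:
\begin{itemize}
\item[(A1)] Each $\Gamma_v/Z_v$ is hyperbolic.
\item[(A2)] For each edge $e=vw$, the groups $Z_v$ and $Z_w$ intersect trivially and generate a finite index subgroup of $\Gamma_e$.
\item[(A3)] For distinct edges $e,e'$ at $v$, the group $Z_v$ has finite index in $\Gamma_e\cap\Gamma_{e'}$.
\end{itemize}
\end{Definition}

This weakens the definition of Croke--Kleiner \cite{ck}, in which $Z_v$ is the center of $\Gamma_v$ and $\Gamma_e\cong\Z^2$.

\begin{Lemma}\label{examples}
If $\Gamma$ contains $\pi_1N$ with finite index and $N$ has type (c) or (d), then $\Gamma$ has an admissible action.
\end{Lemma}

\begin{proof}
Passing to a finite cover of $N$, we may assume $G=\pi_1N$ is normal in $\Gamma$. In type (c), the regular fiber generates the largest cyclic normal subgroup of $G$. This subgroup is therefore normal in $\Gamma$, the quotient is hyperbolic, and we take $T$ to be a point.

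In type (d), let $T$ be the tree dual to the geometric decomposition of the universal cover, and let $Z_v\le G_v$ be generated by the regular fiber. This action of $G$ is admissible. Indeed, (A2) says that adjacent fibers are not parallel, and (A3) holds because distinct boundary lines of the universal cover of a hyperbolic base orbifold have stabilizers with finite intersection.

We show that $T$ can be recovered from $G$. By (A2) and (A3), no nontrivial element of the torsion-free group $G$ fixes a segment of three edges. Suppose $S\le G$ has an infinite cyclic normal subgroup $\langle c\rangle$. If $c$ has an axis, then $S$ acts faithfully on that axis and is virtually cyclic. Otherwise $S$ preserves the bounded fixed tree of $c$, so it stabilizes a vertex or an edge. It follows that the groups $G_v$ are exactly the maximal subgroups among those that have an infinite cyclic normal subgroup and are not virtually abelian. They are pairwise distinct. Distinct vertices $v,w$ are adjacent exactly when $G_v\cap G_w$ contains $\Z^2$, and $Z_v$ is the largest cyclic normal subgroup of $G_v$. So conjugation extends the action on $T$ to $\Gamma$ and permutes the $Z_v$. Conditions (A1)--(A3) persist because $G$ has finite index.
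\end{proof}

\textbf{Planes.} Fix an admissible action and generators $z_v$ of $Z_v$. For an edge $e=vw$, the groups $Z_v$ and $Z_w$ fix both endpoints, so they normalize each other. As they intersect trivially, they generate $A_e=Z_v\times Z_w$. This group is normal in $\Gamma_e$, which acts on it by signed permutations of $z_v,z_w$. Let $n$ be a common multiple of the indices $[\Gamma_e:A_e]$.

Choose coset representatives $t_1,\dots,t_m$ for $A_e$ in $\Gamma_e$, and write $gt_i=a_i(g)t_{g(i)}$ with $a_i(g)\in A_e$. In additive notation, $c(g)=\frac1m\sum_ia_i(g)$ satisfies $c(gg')=c(g)+g\cdot c(g')$, where $g\cdot{}$ is the conjugation action. Also $c(a)=a$ for $a\in A_e$. So $x\mapsto g\cdot x+c(g)$ is a geometric action of $\Gamma_e$ on the square grid $P_e=\frac1nA_e$ with basis $z_v/n,z_w/n$.

Do this for one edge in each orbit and induce up to $\Gamma$. We obtain an action of $\Gamma$ on a disjoint union of grids $P_e\cong\Z^2$, one for each edge of $T$. We call them \emph{planes}. Each carries the $\ell^1$ metric. If $e=vw$, then $z_v$ and $z_w$ translate $P_e$ by $n$ steps along its two axes. A \emph{$v$-line} is a grid line in the direction of $z_v$.

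\begin{Definition}\label{system}
A \emph{system of Helly blocks} is a disjoint union of locally finite Helly graphs $Y_v$, one for each vertex of $T$, with an action of $\Gamma$ such that $gY_v=Y_{gv}$ and $\Gamma_v$ acts geometrically on $Y_v$. It comes with an equivariant family of isometric embeddings $P_e\to Y_v$, for $v\in e$, whose images in each $Y_v$ are pairwise disjoint. We further require maps $\gate_{v,e}\colon Y_v\to P_e$ and an integer $C\ge 0$ such that the following hold for each $\gate=\gate_{v,e}$ and all $x,y\in Y_v$.
\begin{itemize}
\item[(G1)] $d(x,p)\ge d(x,\gate x)+d(\gate x,p)-C$ for all $p\in P_e$.
\item[(G2)] Either $\gate x$ and $\gate y$ lie within $C$ of a common $v$-line of $P_e$, or
\[
d(x,y)\ge d(x,\gate x)+d(\gate x,\gate y)+d(\gate y,y)-C.
\]
\item[(G3)] If $e'=vw$ is an edge other than $e$, then $\gate(P_{e'})$ lies within $C$ of a $v$-line of $P_e$, and the image of each $w$-line of $P_{e'}$ has diameter at most $C$.
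\end{itemize}
\end{Definition}

The maps $\gate_{v,e}$ need not be equivariant. Adding (G1) for the pairs $(x,\gate y)$ and $(y,\gate x)$ and using the triangle inequality gives
\begin{equation}\label{lipschitz}
d(\gate x,\gate y)\le d(x,y)+C.
\end{equation}

\textbf{Constants.} From now on, $O(1)$ denotes a quantity bounded independently of the points, planes and families of balls under discussion. We write $a\approx b$ for $a=b+O(1)$.

\section{A Metric on a Seifert Fibered Block}\label{metric}

In this section and the next, fix a vertex $v$ and write $G=\Gamma_v$, $z=z_v$ and $H=G/\langle z\rangle$. We construct a $G$-invariant metric space that contains the planes at $v$ isometrically and is coarsely an $\ell^1$ product.

\subsection{The Model Graph}

Define $\epsilon\colon G\to\{\pm1\}$ by $gzg^{-1}=z^{\epsilon(g)}$. Adjoin an $n$th root of $z$ by setting
\[
\widehat G=(\langle\sigma\rangle\rtimes G)/\langle\sigma^nz^{-1}\rangle,\qquad g\sigma g^{-1}=\sigma^{\epsilon(g)}.
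\]
Then $G$ has index $n$ in $\widehat G$, and $\widehat G/\langle\sigma\rangle=H$. Let $\sigma$ act on each plane $P_e$ with $v\in e$ as the unit translation whose $n$th power is $z$. The group $\widehat G$ now acts on the set
\[
B=\widehat G\sqcup\bigsqcup_{e\ni v}P_e
\]
with finitely many orbits and finite stabilizers, and $\langle\sigma\rangle$ acts freely.

We make $B$ a graph with three kinds of edges, allowing multiple edges. A \emph{vertical edge} joins each $x\in B$ to $\sigma x$. The remaining edges of the grids are \emph{horizontal edges}. The \emph{bridges} are the edges of a Cayley graph of $\widehat G$ for a finite generating set, together with one free orbit of edges joining $\widehat G$ to each orbit of planes. This graph is connected and locally finite, and $\widehat G$ preserves the three kinds of edges.

Delete the vertical edges and divide by $\langle\sigma\rangle$ to obtain a connected, locally finite graph $\Sigma$. The group $H$ acts geometrically on $\Sigma$, so $\Sigma$ is hyperbolic. Write $\bar x$ for the image of $x\in B$. A path $\gamma$ in $B$ projects to a path $\bar\gamma$ by forgetting its vertical edges. Every path from $\bar x$ to $\bar y$ is the projection of a path from $x$ to $y$. The planes project to pairwise disjoint bi-infinite paths $\ell_e$, which we call the \emph{lines} of $\Sigma$. The other edges of $\Sigma$ are again called bridges. For each line $\ell$, choose a nearest point projection $\pi_\ell\colon\Sigma\to\ell$, and let $d_\ell$ denote distance along $\ell$.

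\begin{Lemma}\label{lines}
The lines are uniform quasigeodesics. There is an integer $K_0\ge1$ such that for each line $\ell$, with $\pi=\pi_\ell$, and all vertices $a,b$ of $\Sigma$:
\begin{enumerate}
\item Every geodesic from $a$ to a vertex of $\ell$ passes within $K_0$ of $\pi a$.
\item If $d_\ell(\pi a,\pi b)>K_0$, then every geodesic $[a,b]$ passes within $K_0$ of $\pi a$ and of $\pi b$.
\item If $a$ and $b$ are adjacent, or lie on a common line $\ell'\ne\ell$, then $d_\ell(\pi a,\pi b)\le K_0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $e=vw$, the image of $z_w$ in $H$ translates $\ell_e$ along itself. Infinite cyclic subgroups of hyperbolic groups are undistorted, and there are finitely many orbits of lines. So the lines are uniform quasigeodesics. Parts (1) and (2) are then standard properties of quasiconvex sets in a hyperbolic space, and (2) bounds $d_\ell(\pi a,\pi b)$ for adjacent $a,b$.

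Let $a,b\in\ell'$. By (2), either their projections are close, or both projections lie within a uniform distance $r$ of $\ell'$. Let $S$ be the set of pairs in $\ell\times\ell'$ at distance at most $r$. The pairs of vertices of $\Sigma$ at distance at most $r$ fall into finitely many $H$-orbits. An element taking one member of $S$ to another stabilizes both lines, and by (A3) there are finitely many such elements. Hence $S$ is finite. Only finitely many orbits of pairs $(\ell,\ell')$ have $S\neq\emptyset$, so we obtain a uniform bound. Enlarging $K_0$ gives (3).
\end{proof}

Consider a path in $\Sigma$ with endpoints $a,b\in\ell$. Each of its visits to another line is preceded by a bridge. Projecting the path to $\ell$ therefore gives
\begin{equation}\label{shadow}
d_\ell(a,b)\le\#\{\text{steps along }\ell\}+2K_0\cdot\#\{\text{steps along bridges}\}.
\end{equation}

For a path $\gamma$ in $B$, let $\hor(\gamma)$ and $\br(\gamma)$ count its steps along horizontal edges and along bridges. Let $\rise(\gamma)$ be the number of vertical steps $x\to\sigma x$ minus the number of vertical steps $\sigma x\to x$. The next lemma controls the curvature caused by the charge.

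\begin{Lemma}\label{curvature}
There is an integer $K\ge0$ such that $|\rise(\gamma)|\le K\br(\gamma)$ for every closed path $\gamma$ in $B$.
\end{Lemma}

\begin{proof}
Without its vertical edges, $B$ is a possibly disconnected $\langle\sigma\rangle$-cover of $\Sigma$. Its monodromy is a homomorphism $\mu\colon H_1(\Sigma)\to\Z$. We have $\rise(\gamma)=-\mu[\bar\gamma]$ for closed $\gamma$, and $|\mu|$ is $H$-invariant.

Collapse each line of $\Sigma$ to a vertex to obtain a graph $\widehat\Sigma$. The lines are disjoint and contractible, so $H_1(\widehat\Sigma)=H_1(\Sigma)$. The image of $\gamma$ in $\widehat\Sigma$ has length $\br(\gamma)$. The graph $\widehat\Sigma$ is quasi-isometric to $\Sigma$ with its lines coned off. Coning off uniformly quasiconvex subgraphs of a hyperbolic graph gives a hyperbolic graph \cite[Proposition 2.6]{kr}, so $\widehat\Sigma$ is hyperbolic.

In a hyperbolic graph, every sufficiently long loop has a nongeodesic subpath of bounded length \cite[III.H.1.13]{bh}. Shortening repeatedly, we find a constant $J$ such that each loop of length $k$ in $\widehat\Sigma$ is, in homology, a sum of at most $k$ loops of length at most $J$. It is thus a sum of at most $Jk$ embedded cycles of length at most $J$.

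It remains to bound $|\mu|$ on such a cycle. The cycle comes from a loop in $\Sigma$ made of at most $J$ bridges and of embedded segments in pairwise distinct lines. Applying \eqref{shadow} to the complement of one segment shows that the segment has length at most $2K_0J$. So the loop has bounded length, and there are finitely many $H$-orbits of such loops.
\end{proof}

\subsection{The Directed Distance}

Put $\Lambda=K+2K_0$ and define
\[
\cost(\gamma)=\hor(\gamma)+\Lambda\br(\gamma)+\rise(\gamma).
\]
Let $\delta(x,y)$ be the infimum of the costs of paths from $x$ to $y$. It may be negative.

\begin{Lemma}\label{cheapest}
The infimum is attained. There is $\kappa$ such that every cheapest path from $x$ to $y$ projects to within Hausdorff distance $\kappa$ of every geodesic $[\bar x,\bar y]$.
\end{Lemma}

\begin{proof}
Let $\gamma$ and $\gamma_0$ be paths from $x$ to $y$, with $\bar\gamma_0$ geodesic. By Lemma \ref{curvature}, their rises differ by at most $K(\br(\gamma)+\br(\gamma_0))$. Since $\Lambda-K\ge1$,
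\[
\cost(\gamma)-\cost(\gamma_0)\ge\operatorname{length}(\bar\gamma)-(\Lambda+K)\,d_\Sigma(\bar x,\bar y).
\]
So the costs are integers bounded below, and a cheapest path satisfies $\operatorname{length}(\bar\gamma)\le(\Lambda+K)d_\Sigma(\bar x,\bar y)$. Its subpaths are also cheapest. Hence $\bar\gamma$ is a uniform quasigeodesic, and the Morse lemma applies.
\end{proof}

The function $\delta$ satisfies the triangle inequality, and $\delta(x,x)=0$ by Lemma \ref{curvature}. Adding a vertical step at either end of a path shows that
\[
\delta(x,\sigma y)=\delta(x,y)+1,\qquad\delta(\sigma x,y)=\delta(x,y)-1.
\]
For $g\in G$, the number $\delta(gx,gy)$ equals $\delta(x,y)$ if $\epsilon(g)=1$ and $\delta(y,x)$ if $\epsilon(g)=-1$. Define
\begin{align*}
u(\bar x,\bar y)&=\tfrac12\big(\delta(x,y)+\delta(y,x)\big),\\
q(x,y)&=\tfrac12\big(\delta(x,y)-\delta(y,x)\big),\\
\eta(x,p,y)&=\delta(x,p)+\delta(p,y)-\delta(x,y)\ge0.
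\end{align*}
Both $u$ and $\eta$ depend only on the images of the points in $\Sigma$. By Lemma \ref{curvature}, a closed path costs at least the length of its projection. Going out and back over a geodesic costs at most $2\Lambda d_\Sigma(\bar x,\bar y)$. So $u$ is a metric on $\Sigma$ with
\begin{equation}\label{compare}
d_\Sigma\le u\le\Lambda d_\Sigma.
\end{equation}

Suppose $\bar p$ is within $r$ of a geodesic $[\bar x,\bar y]$. A cheapest path from $x$ to $y$ contains a point $p'$ with $d_\Sigma(\bar p,\bar p')\le r+\kappa$, and $\eta(x,p,y)\le2u(\bar p,\bar p')$. The same holds with $x$ and $y$ exchanged. Therefore
\begin{equation}\label{additive}
\eta(x,p,y)\le2\Lambda(r+\kappa),\qquad
u(\bar x,\bar p)+u(\bar p,\bar y)-u(\bar x,\bar y)\le2\Lambda(r+\kappa).
\end{equation}
For arbitrary $x,p,y$, choose $m\in B$ with $\bar m$ uniformly close to all three sides of a geodesic triangle with vertices $\bar x,\bar p,\bar y$. By \eqref{additive}, each of $\delta(x,p)$, $\delta(p,y)$ and $\delta(x,y)$ can be split at $m$ with bounded error. This gives
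\begin{equation}\label{center}
\eta(x,p,y)\approx2u(\bar m,\bar p)\approx\eta(y,p,x).
\end{equation}

\begin{Proposition}\label{product}
The formula $d(x,y)=\max\{\delta(x,y),\delta(y,x)\}$ defines an integer valued metric on $B$ with finite balls, on which $G$ acts geometrically. It restricts to the $\ell^1$ metric on every plane. There is a function $h\colon B\to\frac12\Z$ with $h(\sigma x)=h(x)+1$ such that
\begin{equation}\label{l1}
d(x,y)\approx u(\bar x,\bar y)+|h(x)-h(y)|.
\end{equation}
Moreover, $h(x)\approx h(y)$ whenever $x$ and $y$ lie on one horizontal grid line of a plane.
\end{Proposition}

\begin{proof}
The function $d$ is symmetric and $G$-invariant, and it inherits the triangle inequality from $\delta$. We have $d(x,y)=u(\bar x,\bar y)+|q(x,y)|$ and $q(x,\sigma^ky)=q(x,y)+k$. With \eqref{compare}, this shows that $d$ is a metric with finite balls. The action is geometric because $G$ has finite index in $\widehat G$.

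Give a plane coordinates $(s,t)$ in which $\sigma$ adds $1$ to $t$. Let $\gamma$ be any path in $B$ from $(s,t)$ to $(s',t')$. Close it up inside the plane and apply Lemma \ref{curvature} to get $\rise(\gamma)\ge t'-t-K\br(\gamma)$. By \eqref{shadow}, $\hor(\gamma)+2K_0\br(\gamma)\ge|s'-s|$. Hence $\cost(\gamma)\ge|s'-s|+t'-t$, and a grid geodesic attains equality. So on this plane $u=|s'-s|$ and $q=t'-t$, and $d$ is the $\ell^1$ metric.

Fix $x_0\in B$ and put $h(x)=q(x_0,x)$. By \eqref{center},
\[
h(x)+q(x,y)-h(y)=\tfrac12\big(\eta(x_0,x,y)-\eta(y,x,x_0)\big)\approx0.
\]
This proves \eqref{l1}. It also proves the last assertion, since $q$ vanishes on pairs in a horizontal grid line.
\end{proof}

From now on $B$ always carries the metric $d$, rather than the path metric of the model graph.

\section{Constructing a System of Helly Blocks}\label{blocks}

We verify the two hypotheses of Lemma \ref{hull} for $B$, and then prove Proposition \ref{step1}.

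\begin{Lemma}\label{blockcoarse}
$B$ is coarsely Helly.
\end{Lemma}

\begin{proof}
Take a finite family with $d(x_i,x_j)\le r_i+r_j$, and put $t_i=h(x_i)$. Define a function on the vertices of $\Sigma$ by
\[
\varphi(a)=\max_i\big(u(a,\bar x_i)+t_i-r_i\big).
\]
It takes values in $\frac12\Z$ and is bounded below, so it attains its minimum at some vertex $p$. We claim that for all $a$,
\begin{equation}\label{cone}
\varphi(a)\ge\varphi(p)+u(p,a)-O(1).
\end{equation}

Suppose triangles in $\Sigma$ are $r$-slim. Let $C_0=2\Lambda(r+\kappa)$ and fix an integer $k>C_0$. If $d_\Sigma(p,a)\le k$, the claim follows from minimality. Otherwise let $p'$ be the vertex of $[p,a]$ at distance $k$ from $p$, and let $i$ attain the maximum in $\varphi(p')$. Since $\varphi(p')\ge\varphi(p)$, we have $u(p',\bar x_i)\ge u(p,\bar x_i)$. If $p'$ were within $r$ of $[p,\bar x_i]$, then \eqref{additive} would give $u(p,\bar x_i)\ge k+u(p',\bar x_i)-C_0$, a contradiction. So $p'$ is within $r$ of $[a,\bar x_i]$, and
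\[
\varphi(a)\ge u(a,p')+\varphi(p')-C_0\ge u(a,p)+\varphi(p)-\Lambda k-C_0.
\]
This proves \eqref{cone}.

By \eqref{l1} and the hypothesis on the radii, $\varphi(\bar x_j)\le t_j+r_j+O(1)$. Put $t=\varphi(p)$. The definition of $\varphi$, and \eqref{cone} with $a=\bar x_j$, give
\[
u(p,\bar x_j)+(t_j-t)\le r_j,\qquad u(p,\bar x_j)+(t-t_j)\le r_j+O(1).
\]
Choose $x$ over $p$ with $|h(x)-t|\le1$. By \eqref{l1}, $d(x,x_j)\le r_j+O(1)$ for all $j$.
\end{proof}

\begin{Lemma}\label{blocktype}
$B$ has finite type.
\end{Lemma}

\begin{proof}
Fix $o$ and $R$. Put $\alpha^+(x)=d(x,o)-\delta(x,o)$ and $\alpha^-(x)=d(x,o)-\delta(o,x)$. Then
\[
\langle x,o,y\rangle=\min\big\{\alpha^+(x)+\alpha^-(y)+\eta(x,o,y),\ \alpha^-(x)+\alpha^+(y)+\eta(y,o,x)\big\}.
\]
All the summands are nonnegative integers. So the truncation of $\langle x,o,\cdot\rangle$ at $R$ is determined by the truncations of the numbers $\alpha^\pm(x)$ and of the functions $\eta(x,o,\cdot)$ and $\eta(\cdot,o,x)$. We show that $\eta(x,o,\cdot)$ has finitely many possible truncations. The other function is handled by exchanging $\sigma$ and $\sigma^{-1}$.

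Write $(a|b)$ for the Gromov product in $(\Sigma,d_\Sigma)$ based at $\bar o$. By \eqref{compare} and \eqref{center}, there is $R_1$ such that $\eta(x,o,y)<R$ implies $(\bar x|\bar y)\le R_1$. By hyperbolicity, there is an integer $R_2>R_1$ such that $(a|b)\le R_1$ and $(a|a')\ge R_2$ imply $(a'|b)\le R_2$. By Lemma \ref{cheapest}, there is $R_3$ such that whenever $(\bar x|\bar y)\le R_2$, a cheapest path from $x$ to $y$ passes over the $R_3$-ball about $\bar o$. Let $F\subset B$ contain one point over each vertex of that ball. Since $\delta(x,p)+\delta(p,y)$ depends on $p$ only through $\bar p$,
\begin{equation}\label{throughF}
\delta(x,y)=\min_{p\in F}\big(\delta(x,p)+\delta(p,y)\big)\quad\text{whenever }(\bar x|\bar y)\le R_2.
\end{equation}

For each $x$, record two pieces of data. The first is the initial segment of length $R_2$ of a chosen geodesic from $\bar o$ to $\bar x$, or the whole geodesic if it is shorter. The second is the function $p\mapsto\delta(x,p)-\delta(x,o)$ on $F$. Its value at $p$ is an integer between $-\delta(p,o)$ and $\delta(o,p)$. So there are finitely many records.

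Suppose $x$ and $x'$ have the same record. Then $\bar x=\bar x'$ or $(\bar x|\bar x')\ge R_2$. If $\eta(x,o,y)<R$, it follows that \eqref{throughF} applies to both $x$ and $x'$. Hence $\delta(x,y)-\delta(x,o)=\delta(x',y)-\delta(x',o)$, which says $\eta(x,o,y)=\eta(x',o,y)$. The roles of $x$ and $x'$ are symmetric, so their truncated functions agree.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step1}]
Lemmas \ref{hull}, \ref{blockcoarse} and \ref{blocktype} give a locally finite Helly graph $Y_v$ with a geometric action of $\Gamma_v$, containing $B$ as an isometric, coarsely dense subspace. By Proposition \ref{product}, the planes at $v$ are disjoint isometric subspaces of $Y_v$.

Fix an edge $e$ at $v$ and write $\pi=\pi_{\ell_e}$. The points of $B$ over a vertex of $\ell_e$ form a $v$-line of $P_e$. For $x\in B$, choose $\gate x\in P_e$ over $\pi\bar x$ with $|h(\gate x)-h(x)|\le1$. Then $d(x,\gate x)\approx u(\bar x,\pi\bar x)$.

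For $p\in P_e$, Lemma \ref{lines}(1) and \eqref{additive} give $u(\bar x,\bar p)\approx u(\bar x,\pi\bar x)+u(\pi\bar x,\bar p)$. With \eqref{l1}, this proves (G1) on $B$.

If $d_{\ell_e}(\pi\bar x,\pi\bar y)\le K_0$, the first alternative of (G2) holds. Otherwise parts (2) and (1) of Lemma \ref{lines} give
\[
u(\bar x,\bar y)\approx u(\bar x,\pi\bar y)+u(\pi\bar y,\bar y)\approx u(\bar x,\pi\bar x)+u(\pi\bar x,\pi\bar y)+u(\pi\bar y,\bar y),
\]
and \eqref{l1} gives the second alternative.

The first assertion of (G3) follows from Lemma \ref{lines}(3). A $w$-line of $P_{vw}$ is a horizontal grid line, so $h$ varies by $O(1)$ on it and on its image under $\gate$. With \eqref{l1}, this gives the second assertion.

Extend $\gate$ to $Y_v$ by first moving each vertex to a nearest point of $B$. This changes the constants by a bounded amount. Finally, carry out the construction for one vertex in each $\Gamma$-orbit and induce up to $\Gamma$. There are finitely many orbits, so one constant $C$ works for all blocks.
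\end{proof}

\section{Gluing a System of Helly Blocks}\label{gluing}

In this section we prove Proposition \ref{step2}. Let $X$ be the graph obtained from $\bigsqcup_vY_v$ by identifying the two copies of each plane. The planes in a block are disjoint, so each vertex of $X$ lies in at most two blocks. Thus $X$ is connected and locally finite, and $\Gamma$ acts on it geometrically. By Theorem \ref{known}(1), it suffices to show that $X$ has stable intervals and is coarsely Helly.

For each edge $e$ of $T$, the unions of the blocks on the two sides of $e$ meet exactly in $P_e$. So every path from one side to the other meets $P_e$.

Each $Y_v$ is isometrically embedded in $X$. To see this, take a path with endpoints in $Y_v$. It lies in the blocks of a finite subtree containing $v$. If $w\ne v$ is a leaf of that subtree, with edge $e$, then the excursions of the path into $Y_w$ begin and end in $P_e$. They can be replaced by paths in $P_e$ that are no longer, and we induct on the size of the subtree.

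\subsection{Entry Sets}

For $x\in X$ and an edge $e$ of $T$, the \emph{entry set} $E_e(x)$ consists of those $a\in P_e$ such that no other point of $P_e$ is between $x$ and $a$. For each $p\in P_e$, some point of $E_e(x)$ is between $x$ and $p$: among the points of $P_e$ between them, take one closest to $x$. Entry sets let us turn the coarse inequality (G1) into exact statements about geodesics.

\begin{Lemma}\label{localentry}
There is an integer $D_0$ such that for $v\in e$ and $x\in Y_v$, every point of $E_e(x)$ is within $D_0$ of $\gate_{v,e}(x)$.
\end{Lemma}

\begin{proof}
Put $p_0=\gate_{v,e}(x)$ and $\rho=d(x,p_0)$. We first show that $E_e(x)$ is finite. By (G1), the function $\psi(p)=d(x,p)-d(p_0,p)$ on $P_e$ takes values in $[\rho-C,\rho]$. If $E_e(x)$ were infinite, it would have an infinite subset that lies in one closed quadrant at $p_0$ and on which $\psi$ is constant. Every infinite subset of $\mathbb N^2$ contains two distinct points that are comparable coordinatewise. So there would be distinct $a,b\in E_e(x)$ with $\psi(a)=\psi(b)$ and with $b$ between $p_0$ and $a$. Then $d(x,a)-d(x,b)=d(b,a)$, contradicting $a\in E_e(x)$.

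Next we find $x'\in Y_v$ within $C$ of $p_0$ with $E_e(x')=E_e(x)$. If $\rho\le C$, take $x'=x$. Otherwise consider the ball in $Y_v$ of radius $\rho-C$ about $x$ and, for each $p\in P_e$, the ball of radius $d(x,p)-\rho+C$ about $p$. By (G1) the balls of the second kind all contain $p_0$, and each of them meets the first ball. Since $Y_v$ is Helly, they have a common vertex $x'$. The triangle inequality forces $d(x',p)=d(x,p)-\rho+C$ for all $p\in P_e$. Hence $d(x',p_0)=C$ and $E_e(x')=E_e(x)$.

There are finitely many $\Gamma$-orbits of pairs $(x',e)$ with $d(x',P_e)\le C$. Entry sets are equivariant, and those under consideration are finite. So the points of $E_e(x')$ are uniformly close to $x'$, and hence to $p_0$.
\end{proof}

For each $x\in X$, choose a vertex $\tau x$ of $T$ with $x\in Y_{\tau x}$. For a vertex $v$ of $T$, put $E_v(x)=\{x\}$ if $v=\tau x$. Otherwise put $E_v(x)=E_{e'}(x)$, where $e'$ is the first edge of the segment $[v,\tau x]$. In both cases $E_v(x)\subset Y_v$, and for each $p\in Y_v$ some point of $E_v(x)$ is between $x$ and $p$.

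Suppose $c$ is a vertex or an edge of the segment $[\tau x,\tau y]$. A geodesic from $x$ to $y$ meets the corresponding block or plane. Therefore
\begin{equation}\label{exact}
d(x,y)=d(x,a)+d(a,b)+d(b,y)\quad\text{for some }a\in E_c(x),\ b\in E_c(y).
\end{equation}

\begin{Lemma}\label{entry}
\begin{enumerate}
\item If $v\in e$ and $\tau x$ is on the same side of $e$ as $v$, then $E_e(x)$ lies in the $D_0$-neighborhood of $\gate_{v,e}(E_v(x))$.
\item All entry sets have diameter at most $D=4D_0+5C$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $p\in E_e(x)$ and choose $a\in E_v(x)$ between $x$ and $p$. Any point between $a$ and $p$ is between $x$ and $p$, so $p\in E_e(a)$. Now (1) follows from Lemma \ref{localentry}.

For (2), let $\tau x=v_0,v_1,\dots,v_k$ be the segment in $T$ whose last edge is the given edge. Put $e_i=v_{i-1}v_i$ and $E_i=E_{e_i}(x)$. By Lemma \ref{localentry}, $\diam E_1\le2D_0$. By (1) and \eqref{lipschitz}, $\diam E_2\le4D_0+C$.

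Let $2\le i<k$. By (1) and the first part of (G3) in $Y_{v_{i-1}}$, the set $E_i$ lies within $D_0+C$ of a $v_{i-1}$-line of $P_{e_i}$. This does not use any bound on $E_{i-1}$. By the second part of (G3) in $Y_{v_i}$, the image of that line under $\gate_{v_i,e_{i+1}}$ has diameter at most $C$. Using (1) and \eqref{lipschitz} again,
\[
\diam E_{i+1}\le C+2(D_0+2C)+2D_0=D.\qedhere
\]
\end{proof}

Combining \eqref{exact} with Lemma \ref{entry}(2), we see that for any vertex or edge $c$ of $[\tau x,\tau y]$,
\begin{equation}\label{rough}
d(x,y)\ge d(x,a)+d(a,b)+d(b,y)-4D\quad\text{for all }a\in E_c(x),\ b\in E_c(y).
\end{equation}

\subsection{Stable Intervals and the Coarse Helly Property}

\begin{Lemma}\label{stable}
$X$ has stable intervals.
\end{Lemma}

\begin{proof}
Suppose $o$ is between $x$ and a neighbor of $y$, so that $\langle x,o,y\rangle\le2$. Let $v$ be the median of $\tau x,\tau y,\tau o$ in $T$. Choose $a\in E_v(x)$ and $b\in E_v(y)$ as in \eqref{exact}, and choose any $p\in E_v(o)$. Put $k=\langle a,p,b\rangle$. Applying \eqref{rough} to the pairs $(x,o)$ and $(o,y)$ gives
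\[
2d(o,p)+k\le8D+2.
\]
Let $r=\min\{d(a,p),d(a,b)\}$. The balls in $Y_v$ about $a$, $b$ and $p$ of radii $r$, $d(a,b)-r$ and $k$ intersect pairwise, so they have a common vertex. That vertex is between $a$ and $b$, hence between $x$ and $y$, and it is within $8D+2$ of $o$.
\end{proof}

\begin{Lemma}\label{coarse}
$X$ is coarsely Helly.
\end{Lemma}

\begin{proof}
Take a finite family of vertices $x^i$ and radii $r_i$ with $d(x^i,x^j)\le r_i+r_j$, and write $\tau_i=\tau x^i$. Choose $x^i_e\in E_e(x^i)$ for each edge $e$. For a vertex $v$, put $x^i_v=x^i$ if $v=\tau_i$, and otherwise put $x^i_v=x^i_e$, where $e$ is the first edge of $[v,\tau_i]$. For a vertex or edge $c$ of $T$ and indices $i,j$, possibly equal, define
\[
\Delta_c(i,j)=d(x^i,x^i_c)+d(x^i_c,x^j_c)+d(x^j_c,x^j)-r_i-r_j.
\]
By \eqref{rough},
\begin{equation}\label{deficit}
\Delta_c(i,j)\le4D\quad\text{if $c$ lies in }[\tau_i,\tau_j].
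\end{equation}
We will find a vertex $v$ at which all the $\Delta_v(i,j)$ are bounded above by a uniform constant.

\textbf{Step 1.} \emph{There is an integer $L\ge4D$, independent of the family, with the following property. Suppose $w\in e$, both $\tau_i$ and $\tau_j$ are on the $w$ side of $e$, and $\Delta_e(i,j)>L$. Then $x^i_e$ and $x^j_e$ lie within $L$ of a common $w$-line of $P_e$.}

By Lemma \ref{entry} and \eqref{lipschitz}, $x^i_e$ is within $D_0+D+C$ of $\gate_{w,e}(x^i_w)$, and likewise for $j$. If $w\notin[\tau_i,\tau_j]$, then $x^i_w$ and $x^j_w$ lie in one plane $P_{e'}$ of $Y_w$ with $e'\ne e$. In that case (G3) gives the conclusion. If $w\in[\tau_i,\tau_j]$, apply (G2) to $x^i_w$ and $x^j_w$. Its first alternative gives the conclusion. Its second alternative gives
\[
d(x^i_w,x^j_w)\ge d(x^i_w,x^i_e)+d(x^i_e,x^j_e)+d(x^j_e,x^j_w)-O(1).
\]
Then $\Delta_e(i,j)\le\Delta_w(i,j)+O(1)\le4D+O(1)$, which is impossible if $L$ is large enough.

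\textbf{Step 2.} For an edge $e=vw$, draw an arrow from $v$ to $w$ if $\Delta_e(i,j)>5L$ for some $i,j$ with $\tau_i,\tau_j$ on the $w$ side of $e$. \emph{No edge carries arrows in both directions.}

Suppose $i,j$ give an arrow toward $w$ and $k,l$ give an arrow toward $v$. By Step 1, $x^i_e,x^j_e$ are within $L$ of a $w$-line, and $x^k_e,x^l_e$ are within $L$ of a $v$-line. These two grid lines cross at a point $o$. In the $\ell^1$ metric,
\[
d(x^i_e,o)+d(o,x^k_e)\le d(x^i_e,x^k_e)+4L,
\]
and similarly for $j,l$. Hence
\[
d(x^i_e,x^j_e)+d(x^k_e,x^l_e)\le d(x^i_e,x^k_e)+d(x^j_e,x^l_e)+8L.
\]
The edge $e$ separates $\tau_i$ from $\tau_k$, and $\tau_j$ from $\tau_l$. So \eqref{deficit} gives
\[
\Delta_e(i,j)+\Delta_e(k,l)\le\Delta_e(i,k)+\Delta_e(j,l)+8L\le10L,
\]
a contradiction.

\textbf{Step 3.} Start at any vertex of $T$ and follow arrows. By Step 2 this path never backtracks. Every arrow points toward one of the finitely many $\tau_i$, so the path stops at a vertex $v$ with no outgoing arrow. Then $\Delta_v(i,j)\le5L$ for all $i,j$. Indeed, if $v\in[\tau_i,\tau_j]$ this follows from \eqref{deficit}. Otherwise $\tau_i$ and $\tau_j$ lie beyond one edge $e$ at $v$, and $\Delta_v(i,j)=\Delta_e(i,j)\le 5L$.

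Put $s_i=r_i-d(x^i,x^i_v)+3L$. Then $d(x^i_v,x^j_v)\le s_i+s_j$ for all $i,j$, and the case $i=j$ shows $s_i\ge0$. Since $Y_v$ is Helly, some $p\in Y_v$ has $d(p,x^i_v)\le s_i$ for all $i$. Thus $d(p,x^i)\le r_i+3L$ for all $i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step2}]
The group $\Gamma$ acts geometrically on $X$. Apply Lemmas \ref{stable} and \ref{coarse} and Theorem \ref{known}(1).
\end{proof}

\section{Classification of Helly and Biautomatic 3-Manifold Groups}\label{finale}

\begin{proof}[Proof of Theorem \ref{graph}]
Each of the listed groups has an admissible action. For the first class this is Lemma \ref{examples}. For the second we use the Bass--Serre tree, and for the third we let $T$ be a point. Now apply Propositions \ref{step1} and \ref{step2}.
\end{proof}

To handle nonorientable manifolds, we allow extensions of index two in the next statement.

\begin{Proposition}\label{reduced}
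Let $N$ be a reduced manifold that is not closed flat, Nil or Sol. Every group $V$ containing $\pi_1N$ with index at most two is Helly.
\end{Proposition}

\begin{proof}
We go through the types of Section \ref{3mfld}. In type (b), $V$ has a normal subgroup $\Z^2$ of index dividing $4$. Its point group is a $2$-subgroup of $GL_2(\Z)$, so it is conjugate in $GL_2(\R)$ into the symmetry group of a square. Theorem \ref{known}(4) applies. Types (c) and (d) follow from Lemma \ref{examples} and Propositions \ref{step1} and \ref{step2}.

In type (e), $G=\pi_1N$ is hyperbolic relative to its cluster groups. We check that every automorphism $\alpha$ of $G$ permutes the peripheral subgroups, that is, the conjugates of the cluster groups. Every $\Z^2$ in $G$ lies in a peripheral subgroup. Since $G$ is torsion-free, distinct peripheral subgroups intersect trivially, and a peripheral subgroup contains the normalizer of each of its nontrivial subgroups.

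Let $Q$ be peripheral. If its cluster has type (b) or (c), then $Q$ has a nontrivial normal subgroup contained in a $\Z^2$, so $\alpha(Q)$ lies in a peripheral subgroup. In type (d), this argument applies to each vertex stabilizer of $Q$. Adjacent stabilizers intersect nontrivially, so $\alpha$ takes them all into one peripheral subgroup. They generate a normal subgroup of $Q$, so that peripheral subgroup contains $\alpha(Q)$. Applying the same reasoning to $\alpha^{-1}$ shows that $\alpha(Q)$ is peripheral.

Thus $V$ permutes the peripheral subgroups of $G$ by conjugation. Choose orbit representatives $Q_i$ and let $V_i$ be their normalizers in $V$. Then $[V_i:Q_i]\le2$, so $V_i$ is Helly by the previous cases. The inclusion $G\to V$ is a quasi-isometry. It matches the peripheral cosets of $G$ bijectively with the left cosets of the $V_i$, up to uniformly bounded Hausdorff distance. By the Dru\c{t}u--Sapir characterization of relative hyperbolicity in terms of asymptotic cones \cite{ds}, $V$ is hyperbolic relative to the $V_i$. So $V$ is Helly by Theorem \ref{known}(3), or by Theorem \ref{known}(2) if there are no clusters.
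\end{proof}

We need one more decomposition. By Dunwoody's accessibility theorem \cite{dun}, $\pi_1M$ is the fundamental group of a finite graph of groups with finite edge groups, whose vertex groups are finite or one-ended. Let $V$ be a one-ended vertex group. The one-ended group $V\cap\pi_1M^+$ lies in a conjugate of one of the free factors $\pi_1N_i$ of Section \ref{3mfld}. That conjugate is one-ended, so it fixes a vertex of the Bass--Serre tree. Edge groups are finite, so this is the vertex fixed by $V$. Hence
\begin{equation}\label{vertexgroups}
\text{$V$ contains a conjugate of some $\pi_1N_i$ with index at most two.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{classification}]
Under the hypothesis of (1), every vertex group above is Helly, by \eqref{vertexgroups} and Proposition \ref{reduced}. So $\pi_1M$ is Helly by Theorem \ref{known}(2).

Now let $M$ be orientable. A free product is hyperbolic relative to its factors. By Theorem \ref{known}(2) and (3), $\pi_1M$ is Helly if and only if every $\pi_1N_i$ is Helly. By Proposition \ref{reduced}, only the closed flat, Nil and Sol summands need to be examined. Nil and Sol groups are not automatic \cite{ech}, so they are not Helly.

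The holonomy groups of the six closed orientable flat manifolds are the cyclic rotation groups of orders $1,2,3,4,6$ and the group generated by half-turns about three perpendicular axes. The symmetry group of a cube contains all of these except the rotation group of order $6$. The group of order $3$ occurs as the rotations about a diagonal. Theorem \ref{known}(4) completes the proof.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Assume (1). By \eqref{vertexgroups} and Proposition \ref{reduced}, each vertex group in the splitting of $\pi_1M$ above is Helly or virtually abelian. Both kinds of group are biautomatic, by Theorem \ref{known}(2) and \cite[Section 4.2]{ech}. By Neumann--Shapiro \cite{ns}, a finite graph of biautomatic groups with finite edge groups has a biautomatic fundamental group. This proves (3).

Still assuming (1), map $\pi_1M^+$ to the product of the holonomy groups of its closed flat summands, killing the other free factors. The kernel has finite index. By the Kurosh theorem, it is a free product of finitely many groups, each of which is free of finite rank, finite, isomorphic to $\Z^3$, or of finite index in a Helly group. So the kernel is Helly, which proves (4).

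Clearly (3) implies (2). Helly groups are automatic, and automaticity passes to finite index subgroups and overgroups \cite[Section 4.1]{ech}, so (4) implies (2). Finally, if $\pi_1M$ is automatic then so is $\pi_1M^+$, and (1) holds by \cite[Chapter 12]{ech}.
\end{proof}

\begin{thebibliography}{CCGHO25}

\bibitem[AFW15]{afw} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{3-manifold groups}, EMS Series of Lectures in Mathematics, 2015.

\bibitem[BW13]{bw} H. Bigdely and D. Wise, Quasiconvexity and relatively hyperbolic groups that split, \emph{Michigan Math. J.} 62 (2013).

\bibitem[BH99]{bh} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Can84]{can} J. Cannon, The combinatorial structure of cocompact discrete hyperbolic groups, \emph{Geom. Dedicata} 16 (1984).

\bibitem[CCGHO25]{ccgho} J. Chalopin, V. Chepoi, A. Genevois, H. Hirai and D. Osajda, Helly groups, \emph{Geom. Topol.} 29 (2025), 1--70.

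\bibitem[CK02]{ck} C. Croke and B. Kleiner, The geodesic flow of a nonpositively curved graph manifold, \emph{Geom. Funct. Anal.} 12 (2002).

\bibitem[Dah03]{dah} F. Dahmani, Combination of convergence groups, \emph{Geom. Topol.} 7 (2003).

\bibitem[DS05]{ds} C. Dru\c{t}u and M. Sapir, Tree-graded spaces and asymptotic cones of groups, with an appendix by D. Osin and M. Sapir, \emph{Topology} 44 (2005).

\bibitem[Dun85]{dun} M. Dunwoody, The accessibility of finitely presented groups, \emph{Invent. Math.} 81 (1985).

\bibitem[ECH+92]{ech} D. Epstein, J. Cannon, D. Holt, S. Levy, M. Paterson and W. Thurston, \emph{Word processing in groups}, Jones and Bartlett, 1992.

\bibitem[Hae]{hae} T. Haettel, Lattices, injective metrics and the $K(\pi,1)$ conjecture, arXiv:2109.07891.

\bibitem[HHP23]{hhp} T. Haettel, N. Hoda and H. Petyt, Coarse injectivity, hierarchical hyperbolicity and semihyperbolicity, \emph{Geom. Topol.} 27 (2023).

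\bibitem[HP15]{hp} M. Hagen and P. Przytycki, Cocompactly cubulated graph manifolds, \emph{Israel J. Math.} 207 (2015).

\bibitem[HRSS]{hrss} M. Hagen, J. Russell, A. Sisto and D. Spriano, Equivariant hierarchically hyperbolic structures for 3-manifold groups via quasimorphisms, arXiv:2206.12244.

\bibitem[Hod]{hoda} N. Hoda, Crystallographic Helly groups, arXiv:2010.07407.

\bibitem[HV]{hv} S. Hughes and M. Valiunas, Commensurating HNN-extensions: hierarchical hyperbolicity and biautomaticity, arXiv:2203.11996.

\bibitem[KR14]{kr} I. Kapovich and K. Rafi, On hyperbolicity of free splitting and free factor complexes, \emph{Groups Geom. Dyn.} 8 (2014).

\bibitem[KL98]{kl} M. Kapovich and B. Leeb, 3-manifold groups and nonpositive curvature, \emph{Geom. Funct. Anal.} 8 (1998).

\bibitem[Lan13]{lang} U. Lang, Injective hulls of certain discrete metric spaces and groups, \emph{J. Topol. Anal.} 5 (2013).

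\bibitem[Lee95]{leeb} B. Leeb, 3-manifolds with(out) metrics of nonpositive curvature, \emph{Invent. Math.} 122 (1995).

\bibitem[Mie15]{mie} B. Miesch, Gluing hyperconvex metric spaces, \emph{Anal. Geom. Metr. Spaces} 3 (2015).

\bibitem[NeR97]{ner} W. Neumann and L. Reeves, Central extensions of word hyperbolic groups, \emph{Ann. of Math.} 145 (1997).

\bibitem[NS94]{ns} W. Neumann and M. Shapiro, Automatic structures and boundaries for graphs of groups, \emph{Internat. J. Algebra Comput.} 4 (1994).

\bibitem[NiR98]{nir} G. Niblo and L. Reeves, The geometry of cube complexes and the complexity of their fundamental groups, \emph{Topology} 37 (1998).

\bibitem[OV]{ov} D. Osajda and M. Valiunas, Helly groups, coarsely Helly groups, and relative hyperbolicity, arXiv:2012.03246.

\bibitem[Tid16]{tid} J. Tidmore, Cocompact cubulations of mixed 3-manifolds, arXiv preprint, December 2016.

\end{thebibliography}

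\end{document}
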